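\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\al}{\alpha} \newcommand{\del}{\delta} \newcommand{\Del}{\Delta}
\newcommand{\ve}{\varepsilon} \newcommand{\vphi}{\varphi} \newcommand{\om}{\omega}
\newcommand{\Om}{\Omega} \newcommand{\pl}{\partial} \newcommand{\Lam}{\Lambda}
\newcommand{\vt}{\vartheta} \newcommand{\RR}{\mathbb R}
\newcommand{\AAA}{\mathcal A} \newcommand{\BBB}{\mathcal B} \newcommand{\CCC}{\mathcal C}
\newcommand{\LLL}{\mathcal L} \newcommand{\SSS}{\mathcal S} \newcommand{\TTT}{\mathcal T}
\newcommand{\VVV}{\mathcal V} \newcommand{\RRR}{\mathcal R} \newcommand{\OOO}{\mathcal O}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{zam}{Remark}
\newtheorem{opr}{Definition}

\title{Exact solution of Newton's problem of minimal resistance\\ for convex bodies of small height}
\author{Claude}
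\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newton's problem asks for the convex body of least resistance with a given circular base and a given height $M$. The optimal body is known not to be a body of revolution, but its shape has remained unknown for every $M$. We solve the problem for all sufficiently small $M$, with no assumption of symmetry or regularity. Every optimal body is the convex hull of the base and $N$ congruent plane curves, which are determined by an ordinary differential equation. Its top is a regular $N$-gon, and $N=5\pi/(4\sqrt3M)+O(1)$. The solution is unique up to a rotation, except at a sequence of heights where there are exactly two.
\end{abstract}

\begin{quote}{\small {\bf Key words and phrases:}
Newton's problem of minimal resistance, convex bodies, circumscribed cones, fields of extremals.}
\end{quote}

\section{Motivation of the study}

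Let $\Om\subset\RR^2$ be the closed unit disc and $M>0$. Newton's problem for convex bodies, posed by Buttazzo and Kawohl \cite{BK}, is to minimize
\begin{equation}\label{probl}
F(u)=\int_\Om f(|\nabla u(X)|)\,dX,\qquad f(p)=\frac1{1+p^2},
\end{equation}
over all concave functions $u:\Om\to[0,M]$. We take $u$ upper semicontinuous and identify it with the body $\{(X,z):0\le z\le u(X)\}$.

A solution exists \cite{BFK}, and it is not Newton's body of revolution \cite{BrFK}. The other known facts about it are necessary conditions. Its slope avoids the interval $(0,1)$ \cite{BFK}. It is nowhere strictly concave \cite{LP2}. Its extreme points lie in the closure of the set of singular points \cite{Psing}. See \cite{B} for a recent survey.

Several candidates have been proposed. Lachand-Robert and Peletier \cite{LP1} minimized $F$ among convex hulls of the base and a set at the height $M$, and found that the best set is a regular polygon. The computations in \cite{LO,W} showed that curved ribs descending from the vertices of the polygon do better. Wachsmuth \cite{W} conjectured such a structure and computed the ribs from an Euler equation. Lokutsievskiy and Zelikin \cite{LZ} studied analytically the convex hulls of the base and one plane curve, and proved local optimality of their bodies within that class. Candidates with conical parts were later shown to be non-optimal \cite{LWZ}. As is emphasized in \cite{LWZ}, the exact optimal shapes have remained unknown.

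Here we find all global minimizers of \eqref{probl} for small $M$. Our starting point is the construction of Plakhov \cite{P}, who describes a convex surface by the cones circumscribed about it from the points of a line, and uses them to produce local variations. We apply this description to the whole body and obtain from it a sharp lower bound for $F$.

\section{Circumscribed cones and ribbed bodies}\label{sec2}

Throughout, $M$ is small, and $c$, $C$ denote positive constants independent of $M$. As in \cite{LZ}, we use the conjugate function
$$
H(q)=\max_{X\in\Om}\big(u(X)+\langle q,X\rangle\big),\qquad |q|\le H(q)\le |q|+M .
$$
Then $F(u)$ is the integral of $f(|q|)$ against the Monge--Amp\`ere measure of $H$.

For $v\ge0$ put $Q_v=\{H\le e^v\}$. The planes $z+\langle q,X\rangle=e^v$, $q\in\pl Q_v$, envelope the circumscribed cone with the vertex $(0,0,e^v)$. Write the radial function and the support function of $Q_v$ as $e^{v-w(\theta,v)}$ and $e^{v-b(\chi,v)}$. Then $0\le w,b\le2M$ and
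$$
b(\chi,v)=\min_\theta\big(w(\theta,v)+\psi(\chi-\theta)\big),\qquad\text{where }\ \psi(\vphi)=-\ln\cos\vphi .
$$

Suppose for the moment that $H$ is smooth and $D^2H>0$. The plane corresponding to $q$ touches the body at the point $X=\nabla H(q)$, $z=H-\langle q,X\rangle$. Let $\theta$ and $\chi$ be the polar angles of $q$ and $X$, and put
$$
p=|q|=e^{v-w},\qquad \vphi=\chi-\theta,\qquad \eta=\tan\vphi,\qquad t=\frac z{e^v-z}.
$$
Differentiating the equation $H=e^v$, we get
\begin{equation}\label{kin}
b=w+\psi(\vphi),\qquad w_\theta=b_\chi=\eta,\qquad w_v=b_v=-t .
\end{equation}
When $q$ or $X$ moves outward along a ray, $v$ increases and $z$ decreases. Hence $w_{vv}>0$ and $b_{vv}>0$. The sign $\oint$ means integration along $\pl Q_v$, where $d\theta$ and $d\chi$ are both positive measures.

Define
$$
A=\frac{e^{2v}}{(1+p^2)^2},\qquad B=\frac{e^{2v}(3p^2-1)}{(1+p^2)^3},\qquad
L(v,w,\eta,t)=\frac{A-B\eta^2}{1+t}-A_0 ,
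$$
where the subscript $0$ means the value at $w=0$. We have $A_w=A+B$, $A_v=A-B$, and $\beta:=B_0/A_0\in[1,3]$. At $v=w=0$ one has $A=B=1/4$. The functions $e^{2v}A$ and $e^{2v}B$ are analytic in $w$ and $e^{-2v}\in[0,1]$, which makes the estimates below uniform in $v$.

\begin{lemma}\label{l1}
For smooth $H$ with $D^2H>0$ and $v'<v''$,
$$
\int_{Q_{v''}\setminus Q_{v'}}f\det D^2H\,dq=\Big[\frac12\oint f|X|^2d\chi\Big]_{v'}^{v''}+\int_{v'}^{v''}\!\!\oint(L+A_0)\,d\theta\,dv .
$$
\end{lemma}

\begin{proof}
Write $dH=X_r\,dp+pX_a\,d\theta$. Since this form is closed,
$$
2f\,dX_1\wedge dX_2=d\big(f|X|^2d\chi+f'X_a\,dH\big)-(f'X_r^2+pf''X_a^2)\,dp\wedge d\theta .
$$
Apply Stokes' formula and substitute $X_a=\eta X_r$, $X_r=e^v/(p(1+t))$ and $X_r\,dp\wedge d\theta=e^vdv\wedge d\theta$.
\end{proof}

Let $\al=\pi/N$. We look for a body for which $Q_v$ is the intersection of the disc of radius $e^v$ with a concentric regular $N$-gon of inradius $e^{v-b(v)}$. Define $a=a(b)\ge0$ by $\psi(a)=b$. For such a body $\oint L\,d\theta=2N\LLL$, where
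$$
\LLL(v,b,t)=\int_0^{\min(a,\al)}L\big(v,b-\psi(\vphi),\tan\vphi,t\big)\,d\vphi=:\frac{\AAA(v,b)}{1+t}-A_0\min(a,\al).
$$
The Euler equation $(\LLL_t)'=-\LLL_b$ takes the form
\begin{equation}\label{euler}
b'=-t,\qquad \frac{2\AAA\,t'}{1+t}=\AAA_v-(1+2t)\AAA_b+A_0(1+t)^2\cot a\cdot\mathbf 1_{a<\al}.
\end{equation}
For $a<\al$ it is equivalent to the equation studied in \cite{LZ}. It is singular at $b=0$.

\begin{lemma}\label{l2}
(a) There is a function $T(v,b)=a\big(\sqrt{\beta/3}+O(a)\big)$, analytic in $e^{-2v}\in[0,1]$ and small $a$ and independent of $\al$, such that all solutions of $b'=-T$ satisfy \eqref{euler} while $a<\al$. Along them $t'=-\beta/3+O(a)$.

(b) Let $\ell=\al/(\sqrt3M)$ be close to $4/5$, and put $b_1=\psi(\al)$. There is a unique pair $v_0,v_1$, with $(v_0,v_1)/M$ near $(0,1/5)$, such that the solution $\bar b,\bar t$ of \eqref{euler} with $\bar b(v_1)=b_1$, $\bar t(v_1)=t_1:=T(v_1,b_1)$ satisfies
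\begin{equation}\label{bc}
\bar b(v_0)-b_1=v_0,\qquad \bar t(v_0)=t_0:=\frac M{e^{v_0}-M}.
\end{equation}
This pair is analytic in $(M,\ell)$. Moreover, $\bar t\,'=-1+O(M)$ on $(v_0,v_1)$, and
$$
v_0=O(M^2),\qquad v_1=(1-\ell)M+O(M^2),\qquad t_1=\ell M+O(M^2).
$$
\end{lemma}

\begin{proof}
(a) We have $\AAA=A_0(a+a^3/3+\dots)$. With $a$ as the independent variable and $\xi=t/a$, equation \eqref{euler} becomes the analytic system
$$
a\frac{d\xi}{da}=\frac{\beta-3\xi^2}{2\xi}+O(a),\qquad a\frac{dv}{da}=-\frac{\tan a}\xi .
$$
At $a=0$, $v=v_*$, $\xi=\sqrt{\beta(v_*)/3}$ the right hand side vanishes, and its Jacobian in $(\xi,v)$ has the eigenvalues $-3$ and $0$. Neither is a positive integer. So the Briot--Bouquet theorem gives a unique analytic solution with these initial values, and it depends analytically on $e^{-2v_*}$. Eliminating $v_*=v+O(a)$, we obtain $T$.

(b) For $a>\al$ and $v,t,a=O(M)$, equation \eqref{euler} gives $t'=-1+O(M)$. After division by $M$, conditions \eqref{bc} read $v_0/M=O(M)$ and $\ell+(v_1-v_0)/M=1+O(M)$, with analytic remainders. The implicit function theorem applies.
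\end{proof}

\begin{opr}
Let $v_*$ be the zero of $\bar b$. The ribbed body $\BBB_N$ is the convex hull of $\Om\times\{0\}$ and the $N$ ribs
$$
\chi=\frac{2\pi i}N,\qquad |X|=\frac{e^{\bar b(v)}}{1+\bar t(v)},\qquad z=\frac{e^v\,\bar t(v)}{1+\bar t(v)},\qquad v_0\le v\le v_* .
$$
\end{opr}

A rib is the envelope of the lines $z+e^{v-\bar b}|X|=e^v$. By Lemma \ref{l2}, $|X|$ increases with $v$, so the rib is concave. It descends from the height $M$ to the base circle, and for $v\ge v_0$ the sets $Q_v$ have the required form.

The top of $\BBB_N$ is a regular $N$-gon, and by \eqref{bc} the slope along its sides is $1$. Between two adjacent ribs lie a cylindrical piece with horizontal generators ($v<v_1$), a triangle with a vertex on the base circle ($v=v_1$), and two developable pieces ($v>v_1$). Smoothing $H$ and using Lemma \ref{l1}, we find
\begin{equation}\label{FN}
F(\BBB_N)=\frac\pi{1+e^{2v_0}}+\frac N2(e^{v_0}-M)^2\tan\al+2N\int_{v_0}^{v_*}\LLL(v,\bar b,\bar t\,)\,dv .
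\end{equation}

\section{Main results}

\begin{theorem}\label{t1}
There exists $M_0>0$ such that for $0<M\le M_0$ every solution of problem \eqref{probl} coincides, up to a rotation about the vertical axis, with a ribbed body $\BBB_N$, where
$$
\Big|N-\frac{5\pi}{4\sqrt3\,M}\Big|\le C .
$$
\end{theorem}

Section \ref{sec proof} is devoted to the proof. The theorem leaves only the integer $N$ to be chosen, and this is done by comparing the numbers \eqref{FN}.

\begin{corollary}\label{cor}
For small $M$ the solution of \eqref{probl} is unique up to a rotation, unless $M$ belongs to a certain infinite sequence tending to zero. For $M$ in this sequence there are exactly two solutions up to a rotation, $\BBB_N$ and $\BBB_{N+1}$. The least resistance equals
$$
\pi\Big(1-M+\frac{M^2}2-\frac{41}{150}M^3\Big)+O(M^4).
$$
\end{corollary}

\begin{proof}
The right hand side of \eqref{FN} is analytic in $(M,\ell)$ near $(0,4/5)$. On $\BBB_N$ we have $4L=-t+t^2+2w-\eta^2+O(M^3)$. Average over $\theta$ and integrate over $v$. Up to $O(M^4)$, the term $-t$ gives $-(v_0+\al^2/3)$, and the other terms give $\frac23(1-\ell^3)M^3$ on $[v_0,v_1]$ and $\frac32\ell^3M^3$ on $[v_1,v_*]$. Since $v_0+\al^2/3=\frac12(1+\ell^2)M^2+O(M^3)$, we obtain
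$$
F(\BBB_N)=\pi\Big(1-M+\frac{M^2}2\Big)+\frac\pi2M^3\Big(-\frac13-\ell^2+\frac56\ell^3+O(M)\Big).
$$
The last bracket is strictly convex in $\ell$ near $4/5$, and its minimum is $-41/75+O(M)$. So either one value of $N$ is optimal, or two consecutive ones are.

For fixed large $N$ the difference $F(\BBB_N)-F(\BBB_{N+1})$ is analytic in $M$ and takes both signs, hence the ties are isolated. Between the ties the optimal $N$ is constant, while it tends to infinity as $M\to0$. Thus there are infinitely many ties.
\end{proof}

\begin{zam}
We do not compute $M_0$, and the problem for larger heights remains open. The bodies $\BBB_N$ have no conical parts, so the non-optimality criterion of \cite{LWZ} does not apply to them.
\end{zam}

\section{Proof of the main theorem}\label{sec proof}

We regard $v$ as time and the body as a moving convex curve $\pl Q_v$. For $v>v_1$ we extend the Weierstrass argument for the field $T$ to arbitrary convex curves. For $v<v_0$ we compare the body with a truncated cone. On $[v_0,v_1]$ the resulting boundary terms and the term $t^2$ in $L$ compensate for the concave term $-\eta^2$. This leaves an inequality for a single convex curve, with equality only for the regular polygon. At the end we choose $N$ to fit the given solution.

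Until Subsection \ref{ss end} we fix $N$ with $|N-5\pi/(4\sqrt3M)|\le C_0$, and the constants may depend on $C_0$. Then $\ell=4/5+O(M)$ and $\vt_0:=t_0/t_1=5/4+O(M)$.

\subsection{Smoothing. Functionals on slices}

Given $u$, put
$$
H_j=(1-j^{-1})\,H*\varrho_j+j^{-1}\sqrt{|q|^2+M^2/4},
$$
where $\varrho_j$ is an even mollifier. If its support is small enough, then $D^2H_j>0$, $|\nabla H_j|\le1$, $|q|<H_j\le|q|+M$, and $0<z<M$ for $|q|\le e^j$. By weak continuity of the Monge--Amp\`ere measure,
$$
F_j:=\int_{\RR^2}f\det D^2H_j\,dq\to F(u).
$$
From now on $w,b,t$ refer to $H_j$, and $o(1)$ refers to $j\to\infty$ with $M$ fixed. For $v_0\le v\le j$ we have $0<w\le b\le2M$ and $0<t\le t_0$.

A {\it slice} is a $C^{1,1}$ function $w(\theta)$ on the circle such that $\chi=\theta+\arctan w_\theta$ is increasing and bi-Lipschitz. It determines $\vphi,\eta,b$ by \eqref{kin}. Consider functionals
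$$
E(w)=\oint U\,d\chi+V\,d\theta ,
$$
where $U,V$ are functions of $(w,b)$, $w\le b$. We may also view $U$ as a function of $(b,\eta)$ and $V$ as a function of $(w,\eta)$, and the derivatives $U_\eta,V_\eta$ are taken in this sense. Put
\begin{align*}
G[E]&=U+V-\eta U_\eta-\eta V_\eta,\\
\Pi[E](w,b)&=\int_0^{\vphi}\big[U(w,w+\psi(s))+V(b-\psi(s),b)\big]ds,\qquad \psi(\vphi)=b-w,\ \ \vphi\ge0 .
\end{align*}
Thus $\Pi$ is the contribution to $E$ of half a vertex and half a side of a regular polygon.

\begin{lemma}\label{l3}
(a) Let $U,V,U_\eta,V_\eta$ be Lipschitz in $(w,\vphi)$, and of class $C^1$ off finitely many lines $w={\rm const}$, $b={\rm const}$. For a family of slices that is $C^{1,1}$ jointly in $\theta$ and the parameter, we have almost everywhere
$$
\dot E=\oint\dot w\,(G_w\,d\theta+G_b\,d\chi).
$$
Likewise, $(\pl_w+\pl_b)\Pi[E]=\Pi\big[\oint G_b\,d\chi+G_w\,d\theta\big]$.

(b) Call the components of $\{\vphi\ne0\}$ the cells of a slice. If $w$ ranges over $(w_i,b_i)$ on the $i$th cell, call $(w_i,b_i)$ its corner, and define $\vphi_i>0$ by $\psi(\vphi_i)=b_i-w_i$. There is a positive measure $\nu$, depending only on the slice, such that
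$$
E(w)=\sum_i\Pi[E](w_i,b_i)+\int G[E]\,d\nu
$$
whenever $U,V$ are bounded, $U$ is Lipschitz in $w$, and $V$ is Lipschitz in $b$. The $i$th cell has length at least $\vphi_i$, and $\sum\vphi_i+|\nu|=2\pi$.
\end{lemma}

\begin{proof}
(a) The variation of $b$ at fixed $\chi$ equals $\dot w$. Integration by parts gives
$$
\dot E=\oint\dot w\,\big(U_b\,d\chi+V_w\,d\theta-dU_\eta-dV_\eta\big),
$$
with $U_b,V_w$ taken at fixed $\eta$. Substituting $db=\eta\,d\chi$, $dw=\eta\,d\theta$ and $d\eta=(1+\eta^2)(d\chi-d\theta)$ turns the bracket into $G_wd\theta+G_bd\chi$. On the exceptional lines $\dot w=0$ almost everywhere. The formula for $\Pi$ follows from the same identity, because $U_\eta=V_\eta=0$ at $\vphi=0$.

(b) A cell traces a monotone curve between $(w_i,w_i)$ and $(b_i,b_i)$, along which we integrate $(U\,db+V\,dw)/|\eta|$. Over the broken line through the corner this form gives $\Pi(w_i,b_i)$. By Green's formula, applied to each of the two terms, the difference is the integral of $G\,(1+\eta^2)|\eta|^{-3}dw\,db$ over the region between the two paths. The case $U=0$, $V=1$ shows that this measure is finite. Finally, on $\{\vphi=0\}$ we have $d\chi=d\theta$ and $U+V=G$.
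\end{proof}

\subsection{The lower part of the body}

Put $K=8/\pi$. For $0\le\xi\le1$ let $\rho=\sqrt{1-\xi^2}$ and
\begin{equation}\label{jdef}
\jmath(\xi)=1+\xi^2-\frac K3\Big(\rho^5+4\xi\int_0^\xi\rho^3d\xi\Big).
\end{equation}
Then $\jmath''=2-K\rho$, $\ \jmath'(0)=\jmath'(1)=\jmath(1)=0$, and $\jmath-\xi\jmath'=\rho^2-K\rho^3/3$. We claim that
\begin{equation}\label{jest}
c\rho^4\le\jmath\le\tfrac14\rho^4\big(1-\tfrac7{18}\rho\big)\le\tfrac16\rho^2 .
\end{equation}
The first inequality holds since $\jmath''$ changes sign once and $\jmath''(1)=2$. The last is clear. For the middle one, let $D$ be the difference of its sides. Then $D''=\rho\,(K-\frac{35}{24}-3\rho+\frac{35}{18}\rho^2)$ has at most two zeros in $(0,1)$ and is positive near $\xi=1$. As $D'(0)=D'(1)=0$, the function $D$ has no interior minimum. It remains to note that $D(1)=0$ and $D(0)=K/3-61/72>0$.

In this subsection $\LLL$ is taken with the upper limit $a$. We first find $\Psi(v,w)$ with $\Psi(v,0)=0$ and
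$$
\int_0^a\Psi_w(v,b-\psi(\vphi))\,d\vphi=\LLL_t(v,b,T).
$$
This is an Abel equation. If its right hand side is $\sum c_n(v)\tan^{n+1}a$, the substitution $\sin\vphi=\sin a\sin s$ shows that it is solved by
$$
\Psi_w=e^w\sum_{n\ge0}c_n(v)(e^{2w}-1)^{n/2}\Big/\int_0^{\pi/2}\cos^{n+1}s\,ds .
$$
Define the following functions of $(v,b,\vphi)$, with $t=T(v,b)$ substituted:
$$
Y=L_t-\Psi_w,\qquad m=L+\Psi_v-T\Psi_w .
$$
Both have zero integral over $0\le\vphi\le a$. For $Y$ this is the definition of $\Psi$. The integral of $m$ vanishes at $b=0$, and its derivative in $b$ is $\LLL_b+(\pl_v-T\pl_b)\big[\LLL_t(v,b,T)\big]=0$.

Put $\xi=\vphi/a$. Using $\beta a^2=3T^2+O(a^3)$, we get
\begin{equation}\label{Ym}
Y=A_0T\big(\jmath''+O(a)\big),\qquad m=A_0T^2\big(\jmath''+2-6\xi^2+O(a)\big),
\end{equation}
with remainders analytic in $(e^{-2v},a,\xi,\rho)$. Set
$$
J=\int_\vphi^a(\tan s-\tan\vphi)\,Y(v,b,s)\,ds,\qquad g=\min\Big\{1,\Big(\frac{\vt_0T}t\Big)^3\Big\}.
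$$
The function $J$ is even in $\vphi$, and $J=A_0Ta^2(\jmath+O(a)\rho^4)\ge0$. Finally, let
$$
S_1(w)=\oint\Psi\,d\theta+g_1J\,d\chi\quad\text{at }v=v_1,\qquad g_1=\min\{1,(T/t_1)^3\}.
$$

\begin{lemma}\label{l4}
We have
$$
\int_{v_1}^j\!\oint L\,d\theta\,dv\ge S_1(w(\cdot,v_1))+c\RRR-o(1),\quad
\RRR=\int_{v_1}^jA_0\oint\big[(t-T)^2d\theta+w\,d\chi\big]dv .
$$
For $\BBB_N$, the integral of $\oint L\,d\theta$ over $v>v_1$ equals $S_1$.
\end{lemma}

\begin{proof}
Let $S(v)=\oint\Psi\,d\theta+gJ\,d\chi$, $\ I=\int_T^tg\,dt$, and $Z=IJ_\eta-\int_\vphi^am\,ds$. Differentiate $S$. The term $g_tJ\,t_v$ is nonnegative, since $b_{vv}>0$. The term $-gJ_\eta t_\chi d\chi=-Z_tt_\chi d\chi$ equals $\eta Z_b\,d\chi+Z_\vphi(d\chi-d\theta)-dZ$. Therefore
$$
\oint L\,d\theta+S'\ge\oint C_\theta\,d\theta+C_\chi\,d\chi,
$$
where
\begin{align*}
C_\theta&=L+\Psi_v-t\Psi_w-Z_\vphi=\frac{(A-B\eta^2)(t-T)^2}{(1+t)(1+T)^2}+(t-T-I)Y,\\
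C_\chi&=(gJ)_v-t(gJ)_b+\eta Z_b+Z_\vphi .
\end{align*}
We have $0\le t-T-I\le3(t-T)^2/(2\vt_0T)$ and $\jmath''>-0.55$. Hence $C_\theta\ge\frac14A_0(t-T)^2$.

To estimate $C_\chi$, take $\vphi\ge0$ and use the variables $(a,\xi)$, in which
$$
\pl_b=\cot a\,\Big(\pl_a-\frac\xi a\pl_\xi\Big),\qquad
\eta\pl_b+\pl_\vphi=\frac{\tan\vphi}{\tan a}\,\pl_a+\frac1a\Big(1-\xi\frac{\tan\vphi}{\tan a}\Big)\pl_\xi .
$$
The function $J$ contains the factor $(1-\xi)^2$. The function $Z$ and the last coefficient of $\pl_\xi$ contain the factor $1-\xi$. So every term of $C_\chi$, including those coming from the remainders in \eqref{Ym}, retains the factor $1-\xi$. Also, $tg$, $ta^2g_b$, $I$, $a^2I_b$ are $O(a)$ and $g_v=O(1)$, uniformly in $t$. Write $\vt=t/T$, $g=g(\vt)$ and $I=Ti(\vt)$. The leading term of $Z$ is $A_0aT^2\big((1+i)\jmath'+2\xi\rho^2\big)$. Using $3\jmath-3\xi\jmath'-\rho^2\jmath''=\rho^2$, we obtain
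$$
\frac{C_\chi}{A_0T^2}=\rho^2(1-i)+\jmath\,\big[\vt^2g'+3(1+i-\vt g)\big]+O(a)\rho^2 .
$$
We may replace $\vt_0$ by $5/4$, with an error $O(M)\rho^2$. For $\vt\le\vt_0$ the main part is $\rho^2(2-\vt)\ge\frac34\rho^2$. For $\sigma=\vt_0/\vt<1$ it is
$$
\tfrac18\rho^2(1+5\sigma^2)+\tfrac{15}8\jmath\,(3-5\sigma^2)\ge\tfrac18\rho^2,
$$
by \eqref{jest}. Thus $C_\chi\ge cA_0w$.

Now integrate over $v$. We have $S(j)=o(1)$, and $S(v_1)\ge S_1$ because $t\le t_0$. The claim for $\BBB_N$ follows from $\int_0^am\,d\vphi=0$, since $J=0$ where $w=0$.
\end{proof}

\subsection{The top}

With $p=e^{v_0-w}$, define
$$
S_0(w)=\frac{(e^{v_0}-M)^2}2\oint\frac{1-f}{p^2\cos^2\vphi}\,d\chi
=\frac{(e^{v_0}-M)^2}2\oint\big[f+\eta^2(1-p^2)f^2\big]d\theta .
$$
The second form is obtained by integration by parts. Differentiation gives
\begin{equation}\label{S0}
G[S_0]_w=-L_t(v_0,w,\eta,t_0),\qquad G[S_0]_b=O(p-1).
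\end{equation}

\begin{lemma}\label{l5}
Let $\mathcal E=\oint(w-v_0)^2(t_0-t)\,d\chi$, taken at $v=v_0$. Then
\begin{multline*}
F_j\ge\Big\{\frac\pi{1+e^{2v_0}}+S_0(w(\cdot,v_0))+\int_{v_0}^{v_1}\!\!\oint L\,d\theta\,dv+S_1(w(\cdot,v_1))\Big\}\\
+c\RRR-C\mathcal E-o(1).
\end{multline*}
For $\BBB_N$ the expression in braces equals $F(\BBB_N)$.
\end{lemma}

\begin{proof}
On $\OOO=\nabla H_j(Q_{v_0})$ let $u_j=z(X)$ be the smoothed surface, let $u_c\ge u_j$ be the circumscribed cone, and put $\tilde u=\min(u_c,M)$. The function $\tilde u-u_j$ is nonnegative and vanishes on $\pl\OOO$, and ${\rm div}(\nabla u_j/|\nabla u_j|)\le0$. Hence $\int_\OOO|\nabla\tilde u|\ge\int_\OOO|\nabla u_j|$. Since $0\le f(p)-1+p/2\le(p-1)^2$, it follows that
$$
\int_\OOO f(|\nabla u_j|)\ge\int_\OOO f(|\nabla\tilde u|)-\int_{\OOO\cap\{u_c<M\}}(|\nabla u_c|-1)^2 .
$$
The first integral on the right is $\frac12\oint f|X|^2d\chi+S_0$. The second is at most $C\mathcal E$, because its domain is $e^b/(1+t_0)<|X|\le e^b/(1+t)$. It remains to use Lemmas \ref{l1} and \ref{l4} and formula \eqref{FN}.
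\end{proof}

\subsection{A model inequality}

This subsection contains no small parameter. On the domain $-1/5\le k\le y$ put
$$
s=\sqrt{y-k},\quad x=\sqrt{y_+},\quad \Del_k=\frac{k^2}{2+k},\quad\Del_y=\frac{(y-1)^2}{2+y},\quad\Del=\Del_k+\Del_y .
$$
For $k\ge0$ let $\xi=s/x$, so that $\rho=\sqrt k/x$. Define
$$
\begin{array}{lll}
U^0=12\min(1,x^3)\,x^3\jmath(\xi),\quad&V^0=4Kk^{3/2}-12k\quad&\text{for }k\ge0,\\[2pt]
U^0=0,&V^0=6k(y-1-2s^2)&\text{for }k<0,
\end{array}
$$
and
$$
(P^0,R^0)=\begin{cases}
\big(2(y^2-1)+K(1-x^3)\sqrt k,\ \ 4yk-Kxk^{3/2}\big),&k\ge0,\ y\le1,\\
\big(2(x-1),\ k/x\big),&k\ge0,\ y>1,\\
(y-1,\ k),&k<0 .
\end{cases}
$$
These functions are related by $U^0+V^0+2s^2(U^0_k-V^0_y)=6\int_0^kP^0dk$ and $R^0=\pl_y\int_0^kP^0dk$.

Let $\hat P=2(y_+^2-1)$ for $k<0$, $y<1$, and $\hat P=P^0$ elsewhere. Then $\hat P\le P^0$, and $\min(\hat P,0)$ is nondecreasing in both variables. Finally, put
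$$
\Lam(r)=\max_{\del\le1/4}\Big(\del r-\frac{\del^2}2\Big).
$$
Thus $\Lam(r)=r^2/2$ for $r\le1/4$, and $\Lam(r)=r/4-1/32$ for $r\ge1/4$.

\begin{lemma}\label{l6}
For $U=U^0-\Lam(R^0)$ and $V=3-3s^2+V^0-\Lam(\hat P)$ we have
\begin{align*}
G^0&:=U+V+2s^2(U_k-V_y)\ge c\,(1+|y|+k_+x),\\
\Pi^0&:=\int_0^s\big[U(k,k+r^2)+V(y-r^2,y)\big]dr\ge c\,s(1+x)\Del .
\end{align*}
\end{lemma}

\begin{proof}
We write $P,R$ for $P^0,R^0$, and $d=1-x$.

{\it The estimate of $G^0$.} We have
$$
G^0=3+3s^2+6\!\int_0^k\!P\,dk-\Lam(R)-\Lam(\hat P)-2s^2\Lam'(R)R_k+2s^2\Lam'(\hat P)\hat P_y .
$$

Let first $0\le k\le y\le1$. In this proof put $a=1-y^2$, $m=K(x-x^4)$, $\sigma=1-3\rho/\pi$ and $p_1=2a-m$. Since $m\le6a/\pi$, we have $-P=2a-m\rho\ge2a\sigma\ge0$. Also $P_y=R_k=4y\sigma$ and $0\le R\le4y^2\rho^2$. Thus
$$
G^0=3+3y(1-\rho^2)-4y\rho^2(a+|P|)-\tfrac12P^2-\Lam(R)-8y^2(1-\rho^2)\sigma\big(|P|+\Lam'(R)\big).
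$$
Insert $|P|=p_1+m(1-\rho)$, $\ \Lam(R)\le y^2\rho^2$, and
\begin{align*}
\tfrac12P^2&\le2a^2(1-\rho^2)+\tfrac12p_1^2\rho^2-am\rho(1-\rho),\\
\sigma\big(|P|+\Lam'(R)\big)&\le2a-m\rho+\sigma\rho\,(y-6a/\pi).
\end{align*}
The first of these follows from convexity of $P^2$ in $\rho$, and the second from $\Lam'(R)\le\sqrt{R/4}\le y\rho$. The terms containing $m$ explicitly add up to
$$
m\rho(1-\rho)\big[a-4y\rho+8y^2(1+\rho)\big]\ge m\rho(1-\rho)(1-4y+7y^2)\ge0 .
$$
Further, $8\sigma\rho\le2.1$ and $y-6a/\pi\le4(y-\frac34)_+$. Hence
$$
G^0\ge(1-\rho^2)\big[G_1-8.4\,(y-\tfrac34)_+\big]+\rho^2G_2,
$$
where $G_1=1+3y-12y^2+14y^4$ and $G_2=3-4y(a+p_1)-\frac12p_1^2-y^2$.

The square bracket is positive. For $y\le0.4$ we have $1+3y-12y^2\ge0.28$. For $0.4\le y\le0.75$,
$$
G_1=14\big(y^2-\tfrac13\big)^2-\tfrac83y^2+3y-\tfrac59\ge0.19 .
$$
For $y\ge0.75$ the function $G_1$ is convex, and $G_1'(0.75)=8.625$.

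The function $G_2$ is positive too. Indeed, $0\le p_1\le2d$ and $12-4K<1.82$, so
$$
G_2\ge3-(12x^2d+2d^2)-\big(1.82\,x^3(1-x^3)+x^4\big).
$$
For $x\le0.8$ the two parentheses are at most $2.05$ and $0.87$. For $x\ge0.8$ they are at most $1.62$ and $1.1$.

In the other regions the general formula, with $\Lam'\le1/4$, gives directly
$$
\begin{array}{ll}
G^0\ge\frac{11}4+\frac52s^2+(12k-\frac34)(x-1),\quad&k\ge0,\ y>1;\\[3pt]
G^0\ge2+\frac32s^2,&k<0,\ y>1;\\[3pt]
G^0\ge G_1+|k|(9-20y+16y^3)\ge G_1,&k<0\le y\le1;\\[3pt]
G^0\ge1,&k\le y<0 .
\end{array}
$$
In the first line use $s^2\ge x-1$ when $k\le1$. This proves the first estimate.

{\it The estimate of $\Pi^0$.} Let $k\ge0$. Formula \eqref{jdef} says that the derivative of $4K\int_0^s(y-r^2)^{3/2}dr$ in $s$, at fixed $k$, is $12x(2y-k)-12x^3\jmath$. The derivative of $3sx(2y+k)$ is $12x(2y-k)-3k^2/x$. Therefore
\begin{equation}\label{Pi0}
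\Pi^0=3s\big[(1+2x)d^2-kd\big]+I_1-I_2,
\end{equation}
where
$$
I_1=\int_0^s\Big[\frac{3k^2}x-12(1-x^3)_+x^3\jmath-\Lam(R)\Big]ds,\qquad I_2=\int_0^s\Lam(P)\,ds .
$$
Here $k$ is fixed in $I_1$ and $y$ is fixed in $I_2$.

For $x\le1$, by \eqref{jest}, the integrand of $I_1$ is at least
$$
\frac{7k^2\rho}{6x}-k^2y^2\Big[\frac{(4-K\rho)^2}2-3+\frac{7\rho}6\Big]\ge\frac{7k^2\rho}{6x}-5k^2s^4 .
$$
Indeed, $K>5/2$, so the bracket is at most $5-\frac{53}6\rho+\frac{25}8\rho^2$. This does not exceed $5(1-\rho^2)^2$, since $\frac{53}6-\frac{105}8\rho+5\rho^3$ is positive at its minimum point $\rho^2=7/8$. Integrating, and using three terms of the Taylor series of the arcsine, we get
$$
I_1\ge k^2\big(\tfrac76\arcsin\xi-\xi^5\big)\ge0.44\,k^2s/x .
$$
For $x>1$ the integrand is at least $2.5k^2/x$, so the bound $I_1\ge0.44k^2s/x$ persists.

For $x\le1$ we have $P=-2d-(x-x^4)\jmath''(\xi)$, and $P^2$ increases with $\xi$. On $[0,1]$ the function $\jmath''$ has mean $0$ and mean square $2K^2/3-4<1/3$. As $x-x^4\le3xd$, we obtain $I_2\le s(2+1.5x)d^2$. So
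$$
\Pi^0\ge s\big[(1+4.5x)d^2-3kd+0.44k^2/x\big]\ge cs(d^2+k^2),
$$
because $4\cdot5.5\cdot0.44>9$. For $x>1$ we have $I_2\le2sd^2$ and $kd\le0$, so $\Pi^0\ge s[(1+6x)d^2+0.44k^2/x]$.

Now let $k<0$. Here $U=-k^2/2$ and $V=3(1-y)-\Lam(\hat P)+|k|(3+6s^2+6|k|)$. At fixed $y$ this gives
$$
\pl_s\big(\Pi^0-\tfrac12sk^2\big)\ge3(1-y)-\Lam(\hat P)+|k|(3+2s^2).
$$
Integrate from $s=x$, where the estimate is already known. For $y\le1$ the right hand side is at least $(1-y)/2$, since $2(1-y^2)(1+y)\le64/27$ on $[0,1]$. For $y>1$ it is at least $5|k|-\frac{13}4(y-1)$. As $ds\le d|k|/(2x)$, its integral is at least $-2.2xd^2$, which is absorbed by $\Pi^0(0,y)\ge x(1+6x)d^2$.
\end{proof}

\subsection{The middle part}

For $v_0\le v\le v_1$ put $\bar w=\bar b-b_1$, $\om=w-\bar w(v)$ and $\del=t-\bar t=-\om_v$. For any slice $\om$ let
$$
k=\om/b_1,\qquad y=(\om+\psi(\vphi))/b_1 .
$$
For $\BBB_N$ the function $\om=\bar\om$ does not depend on $v$. It consists of $2N$ cells with the corner $(k,y)=(0,1)$, and $E(\bar\om)$ is $2N$ times the value of $\Pi[E]$ at this corner.

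Define $\Phi(v,\om)$ by $\Phi(v,0)=0$ and $\Phi_\om=L_t(v,\bar w+\om,\eta,\bar t\,)$, where we substitute $\eta^2=e^{2(b_1-\om)}-1$, the value corresponding to $y=1$. Put
\begin{gather*}
W=L(v,\bar w+\om,\eta,\bar t\,)+\Phi_v,\qquad
\CCC=\frac14\Big(\oint w\,d\theta-\oint b\,d\chi\Big)=\frac14\oint(\vphi\eta-\psi)\,d\theta,\\
\TTT(\om)=S_0(v_0+\om)+\oint\Phi(v_0,\om)\,d\theta,\qquad
\SSS(\om)=S_1(\om)-\oint\Phi(v_1,\om)\,d\theta .
\end{gather*}
The coefficients of $\SSS$ are defined for $\om\ge0$ and vanish at $\om=0$. We extend them to $\om<0$ by
$$
U=0,\qquad V=\frac{t_1}{4b_1}\,\om\,(\om+\psi-b_1-\vphi\eta).
$$
Let $P=G[\SSS]_w$ and $R=G[\SSS]_b$.

{\it From now on we measure $v$ and $t$ in the unit $t_1$, angles in the unit $\al$, the densities of $L,W,\CCC$ in the unit $t_1^2/4$, and the densities of $F,\RRR,\mathcal E,\SSS,\TTT$ in the unit $t_1^3/4$.} The unit for $P$ and $R$ is then $t_1/4$. The circle has length $2N$, and $h:=v_1-v_0=1/4+O(M)$. All slices below satisfy $-1/5\le k\le y\le C/M$, and $|\vphi|=s(1+O(M))$.

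We compare these objects with the model, using that $b_1=\frac32t_1^2(1+O(M))$ in the old units.

\smallskip
(i) We have $W={\rm const}-3s^2+O(M)(1+|y|)$, and the remainder has derivatives $O(M)$ in $k,y$. Indeed, in the old units $\pl W/\pl(\eta^2)=-1/4+O(M)$ and $W_\om=A+B+2A\bar t\,'+O(M)=O(M)$. The density of $\CCC$ is $\frac32s^2(1+O(M))$.

(ii) The density of $\TTT$ and $G[\TTT]$ are ${\rm const}+O(M)|k|(1+|y|)$. By \eqref{S0}, the coefficients of $d\theta$ and $d\chi$ in its first variation are $O(M)|y-1|$ and $O(M)|k|$.

(iii) By \eqref{Ym}, the coefficients of $4\SSS$ differ from $U^0,V^0$ by $O(\sqrt M)(1+x)^3$, and by $O(M)$ for bounded $y$. Moreover,
$$
|P-P^0|\le C\sqrt{M\Del_y},\qquad|R-R^0|\le C\sqrt{M\Del_k},\qquad R\ge\min(k,0).
$$
Indeed, for $k<0$ we have $P=P^0$ and $R=R^0$. For $k>0$ let $\lambda(w,b)$ be the value of $L_t$ at $v=v_1$, $t=T(v_1,b)$. In the old units,
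$$
P=\lambda(w,b)-\lambda(w,b_1)-(1-g_1)Y,\qquad R=g_1\int_0^w\lambda_b\,dw+g_1'\int_0^wY\,dw .
$$
Here $\pl\lambda/\pl a=1/(2\sqrt3)+O(\sqrt M)$ and $\int_0^wY\,dw=A_0Tw\,(2-\frac23K\rho+O(a))$. This gives the two estimates and shows that both terms of $R$ are nonnegative.

\smallskip
Call a cell {\it good} if its corner satisfies $|k|+|y-1|<1/10$. For a slice, let $n$ be the number of good cells, and put
$$
D=\sum_i\vphi_i\,\Del(k_i,y_i)+|\nu| .
$$
For a functional $E$, let $\mu(E)+\mu_1(E)\vphi$ be the tangent line at $\vphi=1$ to the restriction of $\Pi[E]$ to $k=0$. The number $\mu(E)$ is linear in $E$. The model value of this restriction for $\SSS$ is $\frac32s^4-2s^3$, so $\mu(\SSS)=-1/2+O(M)$.

\begin{lemma}\label{l7}
Let $\gamma=2+O(M)$, and let $E$ be one of the functionals
$$
E_v=\oint W\,d\theta+\CCC+\TTT/h+\gamma\SSS,\qquad E^*=-\CCC+\gamma\SSS .
$$
Then $\mu(E)=O(M)$, and for every slice
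$$
E(\om)-E(\bar\om)\ge\mu(E)(n-2N)+cD+\oint\Big(\frac{\Lam(R^0)}2+c\Del_k\Big)d\chi+\Big(\frac{\Lam(\hat P)}2+c\Del_y\Big)d\theta .
$$
\end{lemma}

\begin{proof}
Adding a constant to the density of $E$ changes neither side. So by (i)--(iii) we may assume that $2E$ is a perturbation of the model with the coefficients $U^0$ and $3-3s^2+V^0$. Let $G^1,\Pi^1$ be the quantities of Lemma \ref{l6} without the terms containing $\Lam$. Then
$$
|2G[E]-G^1|\le C\sqrt M\,(1+|y|+k_+x),\qquad|2\Pi[E]-\Pi^1|\le C\sqrt M\,s(1+x)^3 .
$$
For corners that are not good, the last bound is at most $C\sqrt M\,s(1+x)\Del$.

Consider good corners. On $k=0$, formula \eqref{Pi0} gives $\Pi^1=3s(1-s)^2(1+2s)$. By analyticity, $2\Pi[E]-\Pi^1$ is $O(M)$ in $C^2$ on this line near $s=1$. Hence $\mu,\mu_1=O(M)$, and the difference
$$
\Pi[E]-\mu-\mu_1\vphi-\tfrac12\Pi^1
$$
is $O(M)(s-1)^2$ on $k=0$. Its derivative along $\pl_k+\pl_y$ is $O(\sqrt M)(|k|+|y-1|)$. For $\SSS$ and $\TTT$ this follows from Lemma \ref{l3}(a), (ii) and (iii). For $\CCC$ this derivative is zero. For $\oint W\,d\theta$ it has gradient $O(M)$, and at $(0,1)$ it is proportional to $\LLL_b+(\LLL_t)'=0$. Thus the difference is $O(\sqrt M)\Del$ for good corners.

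Subtract from $E$ the functional $\oint\mu_1d\theta$ and the integral in the statement, with small $c$. By Lemma \ref{l6} and the estimates just obtained, the result has $G\ge c$ and $\Pi\ge c\vphi\Del+\mu\mathbf 1_{\rm good}$. Now apply Lemma \ref{l3}(b).
\end{proof}

\begin{lemma}\label{l8}
Let $n(v),D(v)$ refer to the slice $\om(\cdot,v)$. For any set $\VVV\subset[v_0,v_1]$ of measure at least $1/C_0$,
$$
F_j-F(\BBB_N)+o(1)\ge c\RRR+c\int_{v_0}^{v_1}\Big(D+\oint\del^2d\theta\Big)dv-CM\int_\VVV|n-2N|\,dv .
$$
\end{lemma}

\begin{proof}
All integrals in $v$ are over $[v_0,v_1]$. Put
$$
\ve=\bar t-t_1,\qquad\tau=(t_1-t)_+,\qquad\del_c=\del+\tau .
$$
Then $|\del_c|\le1/4+O(M)$, and $\del_c=-\ve$ where $\tau>0$. Since $w\ge0$,
\begin{equation}\label{klow}
k\ge-\tfrac23\big(\ve+\tfrac12\ve^2\big)(1+O(M))\ge-\big(\tfrac34+O(M)\big)\ve .
\end{equation}

{\it Step 1. Reduction.} Up to a constant, the expression in braces in Lemma \ref{l5} is
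\begin{equation}\label{mid}
\TTT(\om(v_0))+\SSS(\om(v_1))+\int\!\!\oint(L+\Phi_v-\del\Phi_\om)\,d\theta\,dv .
\end{equation}
The integrand equals $W+(1+O(M))\del^2+O(M)\,\del\,(y-1)$. Differentiating $(v_1-v)\TTT(\om(v))$, we replace the first term by $h^{-1}\int\TTT\,dv$. By (ii), all the errors are bounded by
$$
C\sqrt M\int\!\!\oint\big[(\del^2+\Del_y)\,d\theta+(\del_c^2+\tau\ve+\Del_k)\,d\chi\big]dv .
$$

{\it Step 2. A second family of slices.} So far $\del^2$ is integrated against $d\theta$ only. To move a part of it to $d\chi$, define
$$
\zeta(\theta,v)=\min_{v_0\le r\le v_1}\big[w(\theta,r)+\bar t(v)(r-v)\big]-\bar w(v),\qquad\del^*=-\zeta_v .
$$
If $r$ is the point of minimum, then $\del^*=(r-v)(1+O(M))$. Each $\zeta(\cdot,v)$ is a slice, because at an interior minimum
$$
\zeta_{\theta\theta}+1+\eta^2=(w_{\theta\theta}+1+\eta^2)\,b_{vv}/w_{vv}>0 .
$$
Its function $b$ is obtained from $b(\chi,\cdot)$ by the same formula, and $-\bar w(v_0)\le\zeta\le\om$. A star will mark quantities that refer to $\zeta$.

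Fix $\theta$ and consider the set of pairs $(r,v)\in[v_0,v_1]^2$ with $(r-v)(t(r)-\bar t(v))>0$. Integrate $|t(r)-\bar t(v)|$ and $2|r-v|$ over this set, in both orders. Since $t$ decreases and $\bar t\,'=-1+O(M)$, we obtain, up to factors $1+O(M)$,
$$
\int(\om-\zeta)\,dv=\int\big(\tfrac12\del_c^2+\tau\ve\big)dv,\qquad\int\del^{*2}dv=\int\del_c^2\,dv .
$$
Here $\om-\zeta$ is measured in the unit $t_1^2$. The same identities hold at fixed $\chi$, with $b$ in place of $w$.

In \eqref{mid} write $\oint W\,d\theta=\big(\oint W\,d\theta+\CCC(\om)\big)-\CCC(\zeta)-\big(\CCC(\om)-\CCC(\zeta)\big)$. We have $\del^2=\del_c^2+2\tau\ve+\tau^2$. So, by the identities above, the last parenthesis changes the term $\del^2d\theta$ into
\begin{equation}\label{kinetic}
\big(\tfrac14\del_c^2+\tau\ve+\tau^2\big)d\theta+\big(\tfrac14\del_c^2+\tau\ve\big)d\chi+\tfrac14\del^{*2}(d\theta+d\chi),
\end{equation}
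again up to a factor $1+O(M)$.

These slices also control $\mathcal E$. At $v=v_0$ we have $\mathcal E\le CM^2\oint k^2|\del_c|\,d\chi$. Fix $\chi$. For $v-v_0\le\frac12|\del_c(\chi,v_0)|$ the minimum is attained at $r=v_0$, so $k(\chi,v_0)=k^*+O(\del^{*2})$. Hence
$$
\mathcal E\le CM\int\!\!\oint(\Del_k^*+\del^{*2})\,d\chi\,dv .
$$

{\it Step 3. Distributing the term $\SSS(\om(v_1))$.} We choose weights $\kappa,\kappa^*$ vanishing at $v_0$, and take $\gamma=\kappa'(v)$ in $E_v$ and $\gamma=\kappa^{*\prime}$ in $E^*$. First choose them so that $\mu(E_v)=\mu(E^*)=0$. Then add a constant to $\kappa'$ on $\VVV$ so that $\kappa(v_1)+\kappa_1^*=1$, where $\kappa^*_1=\kappa^*(v_1)$. This constant is $O(M)$. Thus $\kappa',\kappa^{*\prime}=2+O(M)$ and $0\le\kappa,\kappa^*\le1/2+O(M)$. Moreover, $\mu(E_v)$ is $O(M)$ on $\VVV$ and zero elsewhere.

By Lemma \ref{l3}(a),
$$
\kappa(v_1)\,\SSS(\om(v_1))=\int\Big[\kappa'\SSS(\om)-\kappa\oint\del\,(P\,d\theta+R\,d\chi)\Big]dv,
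$$
and similarly for $\kappa^*$ and $\zeta$. To pass from $\zeta(v_1)$ to $\om(v_1)$, use the family of slices
$$
\min_{v\le r\le v_1}\big[w(\theta,r)+t_1(r-v_1)\big],\qquad v_0\le v\le v_1 .
$$
Its derivative in $v$ is $\tau$. Where $\tau>0$, it is obtained from $\om(\cdot,v)$ by increasing $k$ and $y$ by a constant lying in $[0,C\ve^2]$. Denote the values of $P,R$ at the shifted point by $P^+,R^+$. Then
$$
\SSS(\om(v_1))=\SSS(\zeta(v_1))+\int\!\!\oint\tau\,(P^+d\theta+R^+d\chi)\,dv .
$$

Thus, up to the errors already listed, \eqref{mid} is the sum of $\int[E_v(\om)+E^*(\zeta)]\,dv$ and the integrals of \eqref{kinetic} and of
$$
(\kappa_1^*\tau P^+-\kappa\del P)\,d\theta+(\kappa_1^*\tau R^+-\kappa\del R)\,d\chi-\kappa^*\del^*(P^*d\theta+R^*d\chi).
$$
For $\BBB_N$ we have $\om=\zeta=\bar\om$, and only the first integral is present.

{\it Step 4. Pointwise estimates.} Apply Lemma \ref{l7} to $E_v(\om)$ and $E^*(\zeta)$. We first ignore the errors of order $\sqrt M$. By the definition of $\Lam$,
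\begin{equation}\label{young}
\tfrac14\del^2-\kappa\del r+\tfrac12\Lam(r)\ge0\qquad\text{for }|\del|\le\tfrac14,\ \ 0\le\kappa\le\tfrac12 .
\end{equation}
Since $\Lam(P^0)\le\Lam(\hat P)$, this handles the starred terms, and also the unstarred ones where $\tau=0$.

Let $\tau>0$, so that $\del=-\ve-\tau$. Put $r=\min(\hat P,0)$. By monotonicity, both $P$ and $P^+$ are at least $r$. So the coefficient of $d\theta$ is at least
$$
(\tau+\tfrac12\ve)^2+(\tau+\tfrac12\ve)\,r+\tfrac14r^2\ge0 .
$$
By (iii) and \eqref{klow}, $\kappa R+\kappa_1^*R^+\ge-\frac45\ve$. So, by \eqref{young} with $\del_c$ in place of $\del$, the coefficient of $d\chi$ is at least $\tau\ve/5$.

The terms $c\Del_k$, $c\Del_y$ of Lemma \ref{l7} have not yet been used. We have $\Lam(R^0)\le C\Del_k$, $\Lam(\hat P)\le C\Del_y$, and $\Lam(\lambda r)\le\lambda^2\Lam(r)$ for $\lambda\ge1$. Hence half of these terms suffice to make the same estimates with a fixed positive fraction of \eqref{kinetic} left over. This fraction and the other half absorb the errors of Steps 1 and 2, the term $C\mathcal E$, and the errors from (iii). For $P^+$ the latter error is at most $C\sqrt M\,\tau(\sqrt{\Del_y}+\ve)$. The lemma now follows from Lemma \ref{l5}.
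\end{proof}

\subsection{End of the proof}\label{ss end}

Let $u$ be a solution of \eqref{probl}.

{\it The choice of $N$.} For any slice, $\sum\vphi_i+|\nu|=2N$. Good cells have $|\vphi_i-1|\le C\sqrt{\Del}$, and the other cells have $\sum\vphi_i\le CD$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{count}
(n-2N)^2\le CND\le CD/M .
\end{equation}
If $D$ is small, then $k$ varies little outside the good cells. So ascending and descending good cells alternate, and $n$ is even.

Apply Lemma \ref{l8} with the integer $N_0$ nearest to $5\pi/(4\sqrt3M)$ and with $\VVV=[v_0,v_1]$. Since $F(u)\le F(\BBB_{N_0})$, inequality \eqref{count} gives $\int D\,dv\le CM$ for large $j$. Hence on at least half of the interval $D\le CM$, the number $n$ is even, and $|n-2N_0|\le C$. Therefore there are an integer $N$ with $|N-N_0|\le C$ and a set $\VVV$ of measure at least $c$ on which $n=2N$ and $D\le CM$. The constants here are absolute, and they fix $C_0$. Passing to a subsequence, we may assume that $N$ does not depend on $j$.

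Now take $\BBB_N$ as the reference body. The normalized quantities $v_0,v_1$, and bounded values of $k,y$, change by $O(M)$. For $v\in\VVV$ each corner lies within $O(\sqrt M)$ of $(0,1)$ or of the diagonal, so the set of good cells does not change. Intersect $\VVV$ with the new interval and apply Lemma \ref{l8} again. This time its last term is zero. Since $F_j\to F(u)\le F(\BBB_N)$, we conclude that
\begin{equation}\label{zero}
\RRR\to0,\qquad\int D\,dv\to0,\qquad\int\!\!\oint\del^2d\theta\,dv\to0 .
\end{equation}

{\it Identification of the body.} Along a subsequence, $D(v)\to0$ for almost all $v\in[v_0,v_1]$. For such $v$ the slice eventually has $2N$ good cells. Their lengths tend to $1$ and their corners tend to $(0,1)$. So the set $Q_v$ of $u$ contains the vertices of the regular $N$-gon corresponding to $\BBB_N$, suitably rotated, and is supported by the lines of its sides. Hence it is this polygon. By the last relation in \eqref{zero}, the rotation does not depend on $v$, and we take it to be the identity.

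We return to the original units and let $w,b$ refer to $u$. Gradients of convergent convex functions converge almost everywhere. So $\RRR\to0$ implies that for $v\ge v_1$
$$
\oint w\,d\chi=0,\qquad\text{and}\qquad w_v=-T(v,b)\ \text{ almost everywhere}.
$$
The first equality holds for all such $v$ by continuity. It means that the part of $\pl Q_v$ inside the circle of radius $e^v$ consists of chords of that circle.

Thus near any point where $w>0$ we have $w=b(v)-\psi(\theta-\chi(v))$, with Lipschitz functions $b$ and $\chi$. The equation $w_v=-T$ forces $\chi'=0$ and $b'=-T(v,b)$. So for each $\theta$ the function $w(\theta,\cdot)$ coincides with that of $\BBB_N$ until it reaches zero. After that it remains zero, being nonincreasing and nonnegative.

We have shown that $H$ coincides with the conjugate function $\bar H$ of $\BBB_N$ outside $Q_{v_0}$. Hence the body contains the $N$ ribs, and $H\ge\bar H$ everywhere. On $Q_{v_0}$ the function $\bar H$ is affine along the rays from the origin, and $H(0)\le M=\bar H(0)$. By convexity, $H\le\bar H$ there. So the body is $\BBB_N$, and Theorem \ref{t1} is proved.

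\begin{thebibliography}{99}

\bibitem{BrFK} F. Brock, V. Ferone and B. Kawohl. A symmetry problem in the calculus of variations. Calc. Var. {\bf 4}, 593--599 (1996).

\bibitem{B} G. Buttazzo. The problem of minimal resistance, old and new. arXiv:2511.01041.

\bibitem{BFK} G. Buttazzo, V. Ferone and B. Kawohl. Minimum problems over sets of concave functions and related questions. Math. Nachr. {\bf 173}, 71--89 (1995).

\bibitem{BK} G. Buttazzo and B. Kawohl. On Newton's problem of minimal resistance. Math. Intell. {\bf 15}, 7--12 (1993).

\bibitem{LO} T. Lachand-Robert and E. Oudet. Minimizing within convex bodies using a convex hull method. SIAM J. Optim. {\bf 16}, 368--379 (2005).

\bibitem{LP1} T. Lachand-Robert and M.\,A. Peletier. Newton's problem of the body of minimal resistance in the class of convex developable functions. Math. Nachr. {\bf 226}, 153--176 (2001).

\bibitem{LP2} T. Lachand-Robert and M.\,A. Peletier. An example of non-convex minimization and an application to Newton's problem of the body of least resistance. Ann. Inst. H. Poincar\'e, Anal. Non Lin\'eaire {\bf 18}, 179--198 (2001).

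\bibitem{LWZ} L. Lokutsievskiy, G. Wachsmuth and M. Zelikin. Non-optimality of conical parts for Newton's problem of minimal resistance in the class of convex bodies and the limiting case of infinite height. arXiv:2009.12128.

\bibitem{LZ} L.\,V. Lokutsievskiy and M.\,I. Zelikin. The analytical solution to Newton's aerodynamic problem in the class of bodies with vertical plane of symmetry and developable side boundary. arXiv:1905.02028.

\bibitem{P} A. Plakhov. Local properties of the surface measure of convex bodies. arXiv:1805.11055.

\bibitem{Psing} A. Plakhov. A solution to Newton's least resistance problem is uniquely defined by its singular set. arXiv:2109.14207.

\bibitem{W} G. Wachsmuth. The numerical solution of Newton's problem of least resistance. Math. Program. {\bf 147}, 331--350 (2014).

\end{thebibliography}

\end{document}
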